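\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Zeros in the Selberg class modulo one]
{The distribution modulo one of zeros in the Selberg class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the ordinates of the zeros of a function in the Selberg
class, and show that they need not be uniformly distributed modulo one.
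We determine the closure of the set of distributions which occur: the
only constraints are those given by the explicit formula. For instance,
there is a function in the class with more than $84\%$ of its zeros at
the points $\frac12+in$, $n\in\Z$, and there is none with $85\%$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cS$ be the Selberg class \cite{Selberg}. Its elements are
Dirichlet series
$$
F(s)=\sum_{n=1}^\infty\frac{a(n)}{n^s}
=\exp\Bigl(\sum_p\sum_{k=1}^\infty\frac{b(p^k)}{p^{ks}}\Bigr),
\qquad \Re s>1,
$$
with $a(n)\ll n^\epsilon$ for every $\epsilon>0$ and $b(n)\ll n^\theta$
for some $\theta<1/2$. One requires that $(s-1)^mF(s)$ be entire of
finite order for some integer $m\geq0$, and that
$$
\Lambda(s):=Q^s\prod_{j=1}^r\Gamma(\lambda_js+\mu_j)\,F(s)
=\omega\,\overline{\Lambda(1-\bar s)},
$$
where $Q,\lambda_j>0$, $\Re\mu_j\geq0$ and $|\omega|=1$. The degree of
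$F$ is $d=2\sum\lambda_j$, and we always suppose it positive.

The non-trivial zeros $\rho=\beta+i\gamma$ of $F$ lie in
$0\leq\beta\leq1$. The number with $0<\gamma\leq T$, counted with
multiplicity, is
$$
N(T)\sim\frac d{2\pi}T\log T .
$$
This paper answers the following question. Given $\alpha>0$, must the
numbers $\alpha\gamma$ be uniformly distributed modulo one?

For the Riemann zeta function they are. Rademacher \cite{Rademacher}
derived this from a formula of Landau \cite{Landau} under the Riemann
Hypothesis, and Elliott \cite{Elliott} and Hlawka \cite{Hlawka} made it
unconditional. The Riemann Hypothesis which Selberg conjectured for
$\cS$ would give the same conclusion for every $F$. Akbary and Murty
\cite{AM} showed that an average zero-density hypothesis is enough, and
verified it in cases of degree one and two. Ford, Soundararajan and
Zaharescu \cite{FSZ} studied the secondary terms, again under a density
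hypothesis. These works leave open whether any hypothesis is needed.

We will see that one is needed, for every $\alpha$, and that the failure
can be measured exactly. Set
$$
\kappa(\alpha):=\Bigl(\sum_{k=-\infty}^\infty
\frac1{\cosh\pi k\alpha}\Bigr)^{-1}.
$$
In \S\ref{sect:AP} we prove that
\begin{equation}\label{eq:sup}
\sup_{F\in\cS}\ \liminf_{T\to\infty}\frac1{N(T)}
\#\{0<\gamma\leq T:\ \alpha\gamma\in\Z\}=\kappa(\alpha),
\end{equation}
and that the same holds with $\limsup$. Here $\kappa(1)=0.8472\ldots$,
and $\kappa(\alpha)\to1$ as $\alpha\to\infty$.

To describe all the distributions which can occur, one has to keep track
of $\beta$ as well. Let $C_\alpha$ be the cylinder obtained from the
strip $|\Re z|\leq1/2$ by identifying $z$ with $z+i/\alpha$, and define a
probability measure on $C_\alpha$ by
$$
\mu_{F,T}:=\frac1{N(T)}\sum_{0<\gamma\leq T}\delta_{\rho-1/2}.
$$
In \S\ref{sect:explicit} we deduce from the explicit formula that any
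limit point $\mu$ of these measures is invariant under
$z\mapsto-\bar z$ and satisfies Landau's conditions
\begin{equation}\label{eq:Landau}
\int e^{2\pi k\alpha z}\,d\mu(z)=0\qquad(k\in\Z,\ k\neq0).
\end{equation}
In \S\ref{sect:mod1} we show that, conversely, every such $\mu$ is
approximated as closely as we wish by the zeros of some $F\in\cS$.

The examples come from a general theorem, proved in
\S\ref{sect:construction}. The explicit formula bounds a certain positive
linear statistic of any subset of the zeros. We show that a symmetric set
which obeys this bound with a little to spare lies among the zeros of an
element of $\cS$, provided the degree is large. The functions obtained
have gamma factor $q^{s/2}\Gamma_\R(s)^d$ with $q$ and $d$ integers. Each
of their Euler factors has $d$ local roots, all of modulus one, and they
satisfy Selberg's normalisation
$\sum_{p\leq x}|a(p)|^2/p=\log\log x+O(1)$.

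For a measure carried by the critical line, \eqref{eq:Landau} is Weyl's
criterion. Our counterexamples therefore have a positive proportion of
their zeros off that line, and so they also violate the Riemann
Hypothesis for $\cS$. We do not expect them to be automorphic. For
automorphic $L$--functions of large degree the question remains open, and
our results show that it cannot be settled from the axioms alone.

Euler products with prescribed zeros, but with no functional equation,
were constructed by Seip \cite{Seip} and by Bochkov and Romanov
\cite{BR}. As in those papers, and in the work of Diamond, Montgomery and
Vorhauer \cite{DMV} on Beurling primes, we replace a continuous measure
by a nearby discrete one. The additional point here is to do so while
keeping an exact functional equation.

We write $s=\sigma+it$, $\br t=|t|+2$ and
$\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$. An integral over $(a)$ is taken
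upwards along the line with real part $a$. Convergence of measures is
weak convergence.

\section{The linear statistic $D_h$}\label{sect:explicit}

\subsection{A positive test function}

For $h>0$ let
$$
k_h(z):=\frac{\pi}{2h}\sec\frac{\pi z}{2h},\qquad|\Re z|<h .
$$
This function has positive real part, and it decays exponentially as
$|\Im z|\to\infty$. With $h=1/2$ it is the kernel behind the
unconditional discriminant bounds of Odlyzko and Poitou, see
\cite{Odlyzko}. For real $u$ we have
\begin{equation}\label{eq:FT}
\int_{-\infty}^\infty k_h(z-it)e^{iut}\,dt=\frac{\pi e^{uz}}{\cosh hu}.
\end{equation}
For imaginary $z$ this is the Fourier transform of $1/\cosh$, and the
general case follows by analytic continuation.

If $\cZ$ is a multiset in $|\sigma-\frac12|<h$, invariant under
$s\mapsto1-\bar s$, define
$$
D_h(\cZ;t):=\sum_{\rho\in\cZ}\Re k_h(\rho-\tfrac12-it).
$$
Since $k_h(-\bar z)=\overline{k_h(z)}$, the real part may be omitted
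when the sum converges absolutely.

\begin{lem}\label{lem:explicit}
Let $\cZ_F$ be the multiset of non-trivial zeros of $F\in\cS$, and let
$h>1/2$. Then
$$
D_h(\cZ_F;t)=\frac d2\log\br t+O_{F,h}(1).
$$
\end{lem}

\begin{proof}
With $m$ minimal, $\xi(s)=s^m(s-1)^m\Lambda(s)$ is entire of finite
order, and its zeros are $\cZ_F$. Fix $1/2<h'<h$. Integrating around
rectangles of suitable heights gives
$$
D_h(\cZ_F;t)=\frac1{2\pi i}
\Bigl(\int_{(1/2+h')}-\int_{(1/2-h')}\Bigr)
\frac{\xi'}{\xi}(z)\,k_h(z-\tfrac12-it)\,dz .
$$
On the first line the series for $F'/F$ converges absolutely. Hence, by
Stirling's formula and with $\tau=\Im z$,
$$
\frac{\xi'}{\xi}(z)=\frac d2\log\br\tau+O(1)
=\frac d2\log\br t+O(1+|\tau-t|).
$$
By the functional equation, $-\xi'/\xi$ satisfies the same estimate on
the second line. Now use \eqref{eq:FT} with $u=0$.
\end{proof}

\subsection{Landau's conditions}

\begin{defn}
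A measure on $C_\alpha$ is symmetric if it is invariant under
$z\mapsto-\bar z$. A Landau measure is a symmetric probability measure
which satisfies \eqref{eq:Landau}.
\end{defn}

\begin{thm}\label{thm:necessary}
For $F\in\cS$, every limit point of $\mu_{F,T}$ as $T\to\infty$ is a
Landau measure.
\end{thm}

\begin{proof}
Symmetry comes from the functional equation. Lemma~\ref{lem:explicit}
with $h=1$ shows that $O(\log\br t)$ zeros have $|\gamma-t|\leq1$.
Multiply the formula of that lemma by $e^{iut}$ and integrate over
$[0,T]$. By \eqref{eq:FT} we obtain, for fixed real $u$,
$$
\frac{\pi}{\cosh u}\sum_{0<\gamma\leq T}e^{u(\rho-1/2)}
=\frac d2\int_0^Te^{iut}\log\br t\,dt+O(T).
$$
For $u=0$ this is the asymptotic formula for $N(T)$. For
$u=2\pi k\alpha\neq0$ the right side is $O(T)=o(N(T))$.
\end{proof}

\section{Euler products with prescribed zeros}\label{sect:construction}

By Lemma~\ref{lem:explicit}, any part $\cZ$ of $\cZ_F$ has
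$D_h(\cZ;t)\leq\frac d2\log\br t+O(1)$ for all $h>1/2$. We now prove an
approximate converse.

\begin{thm}\label{thm:prescribed}
Given $0<b<h<1/2$ and $0<\eta<1$, there is a number $d_0$ with the
following property. Let $d\geq d_0$ be an integer. Let $\cZ$ be a
multiset in $|\sigma-\frac12|\leq b$, invariant under $s\mapsto\bar s$
and $s\mapsto1-s$, such that
\begin{equation}\label{eq:hyp}
D_h(\cZ;t)\leq(1-\eta)\frac d2\log\br t+O(1)\qquad(t\in\R).
\end{equation}
Then for every sufficiently large integer $q$ there are numbers
$a_p\in(-2,2)$, with $\sum_{p\leq x}a_p^2/p=\log\log x+O(1)$, for which
\begin{equation}\label{eq:shape}
F(s)=\prod_p\bigl(1-a_pp^{-s}+p^{-2s}\bigr)^{-1}
\bigl(1-p^{-(d-2)s}\bigr)^{-1}
\end{equation}
has these properties:
\begin{enumerate}
\item $\Lambda(s)=q^{s/2}\Gamma_\R(s)^dF(s)$ is entire of finite order,
and $\Lambda(s)=\Lambda(1-s)$;
\item $F$ vanishes at each point of $\cZ$, with at least the prescribed
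multiplicity.
\end{enumerate}
In particular, $F$ is an element of $\cS$ of degree $d$.
\end{thm}

The last assertion follows from (1), because the $d$ local roots in
\eqref{eq:shape} have modulus one.

The proof occupies the rest of this section. Put $c=\frac12+h$. To the
right of the line $\sigma=c$ we define $\Lambda$ by an Euler product. In
the strip $1-c<\sigma<c$ we define it as a Blaschke product times a
symmetric Cauchy integral. A contraction argument then makes the two
definitions agree on the line.

Choose $\delta=\delta(b,h,\eta)$ with $0<\delta<\min(h-b,1-c,1/3)$, so
small that
\begin{equation}\label{eq:delta}
\sin^2(\tfrac\pi4-u)\leq(1+\tfrac\eta2)\sin^2(x-u)
\quad\text{for }|u|\leq\frac{\pi b}{4h},\quad
0\leq\frac\pi4-x\leq\frac{\pi\delta}{4h}.
\end{equation}
This is possible because the left side is bounded away from zero. We take
$$
d_0=\frac{16}{\delta\eta}.
$$
Implied constants in this section may depend on $b,h,\eta,d$ and $\cZ$.
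They do not depend on $q$.

\subsection{A Blaschke product}

\begin{lem}\label{lem:B}
There is a function $B$, holomorphic on a neighbourhood of the strip
$1-c\leq\sigma\leq c$, which vanishes on $\cZ$ with the prescribed
multiplicities and satisfies $B(s)=B(1-s)=\overline{B(\bar s)}$. In the
strip $|B|\leq1$, with equality on the boundary. Moreover
$$
\frac{B'}B(c+it)\ll\log\br t,
$$
and
$$
\frac1{B(s)}\ll\br t^{\delta(1-\eta/2)d/2}
\qquad(c-\delta\leq\sigma\leq c).
$$
\end{lem}

\begin{proof}
Adding a point to $\cZ$ does not affect \eqref{eq:hyp}, so we may assume
that $\frac12$ has even multiplicity. The map
$\phi(s)=\tan\frac{\pi}{4h}(s-\frac12)$ takes the open strip conformally
onto the unit disc. By \eqref{eq:hyp}, $O(\log\br t)$ points of $\cZ$
have ordinate within $1$ of $t$. As $1-|\phi(\rho)|$ is exponentially
small in $|\Im\rho|$, the points $\phi(\rho)$ satisfy the Blaschke
condition, and they accumulate at most at $\pm i$.

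Let $B$ be their Blaschke product, with the usual normalisation, composed
with $\phi$. It continues across both boundary lines. It has the stated
symmetries, since $\phi(\cZ)$ is invariant under negation and
conjugation.

Write $\frac\pi{4h}(s-\frac12)=x+iy$ and
$\frac\pi{4h}(\rho-\frac12)=u+iv$. The factor of $B$ belonging to $\rho$
has modulus $|\sin(x-u+i(y-v))/\cos(x+u+i(y-v))|$. Therefore
\begin{equation}\label{eq:green}
\log\frac1{|B(s)|}=\frac12\sum_{\rho\in\cZ}
\log\Bigl(1+\frac{\cos2x\cos2u}{\sin^2(x-u)+\sinh^2(y-v)}\Bigr).
\end{equation}
Differentiating at $x=\pi/4$, and then pairing $u$ with $-u$, we find
\begin{align*}
\frac{B'}B(c+it)
&=\frac\pi{4h}\sum_{\rho\in\cZ}
\frac{\cos2u}{\sin^2(\frac\pi4-u)+\sinh^2(y-v)}\\
&=\frac\pi{2h}\sum_{\rho\in\cZ}
\frac{\cos2u\,\cosh2(y-v)}{\cosh^22(y-v)-\sin^22u}=D_h(\cZ;t).
\end{align*}
This gives the first estimate.

Now let $c-\delta\leq\sigma\leq c$, so that
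$0\leq\cos2x\leq\pi\delta/(2h)$. Using $\log(1+X)\leq X$ and
\eqref{eq:delta} in \eqref{eq:green}, we get
$$
\log\frac1{|B(s)|}\leq(1+\tfrac\eta2)\,\delta\,D_h(\cZ;t).
$$
The second estimate follows from \eqref{eq:hyp}, since
$(1+\frac\eta2)(1-\eta)\leq1-\frac\eta2$.
\end{proof}

\subsection{A random Euler product}

The numbers $a_p$ will be small perturbations of signs. Following Wintner
\cite{Wintner}, we choose the signs at random.

\begin{lem}\label{lem:H}
There are signs $\epsilon_p=\pm1$ such that
$$
H(s)=\prod_p\bigl(1-\epsilon_pp^{-s}+p^{-2s}\bigr)^{-1}
\bigl(1-p^{-(d-2)s}\bigr)^{-1}
$$
continues to a holomorphic function without zeros in $\sigma>1/2$, and
$$
H(s)^{\pm1}\ll\br t,\qquad\frac{H'}H(s)\ll\log\br t
\qquad(\sigma\geq c-\delta).
$$
\end{lem}

\begin{proof}
Take independent uniform signs. Almost surely
$S(s)=\sum\epsilon_pp^{-s}$ converges in $\sigma>1/2$. Fix
$1/2<\sigma_0<\sigma_1<c-\delta$. For $\sigma\geq\sigma_0$ and
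$|\omega|=1$, the inequality $\cosh X\leq e^{X^2/2}$ gives
$$
\E\exp\bigl(4\Re(\omega S(s))\bigr)
\leq\exp\Bigl(8\sum_pp^{-2\sigma_0}\Bigr).
$$
Taking $\omega=\pm1,\pm i$ shows that $\E\,e^{2|S(s)|}\ll1$. So we can
fix signs for which $S$ converges in $\sigma>1/2$ and
$$
\int_{\sigma_0}^3\int_{-\infty}^\infty
e^{2|S(\sigma+it)|}\,\frac{dt\,d\sigma}{\br t^2}<\infty .
$$
Since $e^{2|S|}$ is subharmonic, it follows that
$|S(s)|\leq\log\br t+O(1)$ for $\sigma_1\leq\sigma\leq2$. For
$\sigma\geq2$ this bound is trivial.

The Dirichlet series $\log H-S$ converges absolutely in $\sigma>1/2$.
Hence $|\log H(s)|\leq\log\br t+O(1)$ for $\sigma\geq\sigma_1$, and
Cauchy's estimate bounds the derivative.
\end{proof}

\subsection{Moving mass onto the primes}

Let $\cM$ be the space of real measures $w$ on $(0,\infty)$ for which
$$
\|w\|:=\int x^{-c}\,d|w|(x)<\infty .
$$
We identify $w$ with the function $w(s)=\int x^{-s}\,dw(x)$ on the line
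$\sigma=c$. Under multiplication of these functions, $\cM$ is a real
Banach algebra with unit. A Dirichlet series $\sum c_nn^{-s}$ with real
coefficients has norm $\sum|c_n|n^{-c}$.

Let $J_x$ be the set of primes in $[x,x+x^{1-\delta}]$. Ingham
\cite{Ingham} proved that $[x,x+x^\theta]$ contains
$(1+o(1))x^\theta/\log x$ primes when $5/8<\theta<1$. Since
$1-\delta>\max(c,2/3)$, we can fix $x_0\geq10^5$ such that
$\#J_x\geq x^c$ for all $x\geq x_0$. For $w\in\cM$ define
$$
P_w(s):=\int_{[x_0,\infty)}\frac1{\#J_x}\sum_{p\in J_x}p^{-s}\,dw(x)
=\sum_{p\geq x_0}b_pp^{-s}.
$$
The coefficients $b_p$ are real and linear in $w$. Since $p\geq x$ for
$p\in J_x$, and $\#J_x\geq x^c$, we have
\begin{equation}\label{eq:P}
\|P_w\|\leq\|w\|,\qquad|b_p|\leq\|w\| .
\end{equation}

\begin{lem}\label{lem:move}
The function $e_w:=P_w-w$ extends continuously from the line $\sigma=c$
to the strip $c-\delta\leq\sigma\leq c$. The extension is holomorphic in
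the interior, is linear in $w$, and satisfies
$e_w(\bar s)=\overline{e_w(s)}$ and
$$
e_w(s)\ll\|w\|\br t .
$$
\end{lem}

\begin{proof}
We use the formula
$$
e_w(s)=\int_{[x_0,\infty)}\frac1{\#J_x}
\sum_{p\in J_x}(p^{-s}-x^{-s})\,dw(x)-\int_{(0,x_0)}x^{-s}\,dw(x).
$$
Let $c-\delta\leq\sigma\leq c$. In the first integral,
$$
|p^{-s}-x^{-s}|\leq|s|(p-x)x^{-\sigma-1}
\leq|s|x^{-\sigma-\delta}\leq|s|x^{-c}.
$$
In the second, $|x^{-s}|\leq x_0^\delta x^{-c}$. The lemma follows by
dominated convergence.
\end{proof}

For $\|w\|\leq1/20$ put $a_p=\epsilon_p+b_p$ and
$$
y_p(s):=\frac{b_pp^{-s}}{1-\epsilon_pp^{-s}+p^{-2s}},\qquad
E_w:=\prod_{p\geq x_0}(1-y_p)^{-1}.
$$
Then $HE_w$ is the Euler product \eqref{eq:shape}. By \eqref{eq:P} we
have $|a_p|<2$ and $\sum|a_p^2-1|/p<\infty$, as the theorem requires.

\begin{lem}\label{lem:N}
For $\|w\|\leq1/20$, $E_w$ is a Dirichlet series which converges
absolutely in $\sigma\geq c$. On this ball the map $N(w):=E_w-1-P_w$
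satisfies $N(0)=0$ and
$$
\|N(w)-N(w')\|\leq\tfrac14\|w-w'\| .
$$
\end{lem}

\begin{proof}
For $p\geq10^5$ we have
$\|(1-\epsilon_pp^{-s}+p^{-2s})^{-1}-1\|\leq1/100$. So the linear map
$w\mapsto\sum y_p-P_w$ has norm at most $1/100$, and
$$
\sum_p\|y_p\|\leq\frac1{16},\qquad
\sum_p\|y_p-y_p'\|\leq\frac{101}{100}\|w-w'\| .
$$
Expand $E_w=\sum_{j\geq0}Y_j$, where $Y_j$ is the sum of all monomials of
degree $j$ in the $y_p$. Then $\|Y_j\|\leq16^{-j}$, and
$$
\|Y_j-Y_j'\|\leq j\,16^{1-j}\sum_p\|y_p-y_p'\| .
$$
Since $\sum_{j\geq2}j\,16^{1-j}=31/225$, the Lipschitz constant of $N$ is
at most $\frac1{100}+\frac{101}{100}\cdot\frac{31}{225}<\frac14$.
\end{proof}

\subsection{Bounding the Cauchy integral}

Set
$$
G(s):=q^{s/2}\Gamma_\R(s)^d,\qquad W(s):=\frac{G(s)H(s)}{B(s)} .
$$
In the strip $c-\delta\leq\sigma\leq c$ the function $W$ is holomorphic,
has no zeros and decays exponentially. We will integrate it against the
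kernel of the smoothed approximate functional equation
\cite[\S5.2]{IK},
$$
K(z,s):=\frac{e^{(z-s)^2}}{z-s}+\frac{e^{(z+s-1)^2}}{z+s-1}=K(z,1-s).
$$
Let $f$ be continuous and of polynomial growth on the line
$\sigma=c-\delta$. Then
$$
If(s):=\frac1{2\pi i}\int_{(c-\delta)}W(z)f(z)K(z,s)\,dz
$$
is holomorphic in $\sigma>c-\delta$, because $c-\delta>1/2$. Denote by
$\cR f$ the restriction of $If/W$ to the line $\sigma=c$.

\begin{lem}\label{lem:R}
Suppose that $f(\bar s)=\overline{f(s)}$ and $|f(s)|\leq M\br t$ on
$\sigma=c-\delta$. Then $\cR f\in\cM$, and for $q\geq2$
$$
\|\cR f\|\ll Mq^{-\delta/2}\log q .
$$
\end{lem}

\begin{proof}
Write $z=c-\delta+i\tau$, $s=c+it$ and $r=\bigl||\tau|-|t|\bigr|$. The
function $t\mapsto\log|G(c+it)|$ is even, and its derivative is bounded
independently of $q$. Together with Stirling's formula this gives
$$
\frac{G(z)}{G(s)}=\frac{G(z)}{G(c+i\tau)}\cdot\frac{G(c+i\tau)}{G(s)}
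\ll q^{-\delta/2}\br\tau^{-\delta d/2}e^{O(r)} .
$$
Combining this with Lemmas~\ref{lem:B} and~\ref{lem:H}, we get
$$
\frac{W(z)f(z)}{W(s)}
\ll Mq^{-\delta/2}\br\tau^{2-\delta\eta d/4}\br t\,e^{O(r)}
\ll Mq^{-\delta/2}\br t^{-1}e^{O(r)} .
$$
In the last step we used $\delta\eta d\geq16$ and
$\br t\leq(1+r)\br\tau$.

Both $K$ and $\partial K/\partial s$ are $O(e^{-r^2/2})$. The same two
lemmas show that $W'/W(s)\ll\log(q\br t)$. Hence $g(t):=\cR f(c+it)$
satisfies
$$
|g(t)|+|g'(t)|\ll Mq^{-\delta/2}\,\frac{\log(q\br t)}{\br t}.
$$
By Plancherel's theorem and the Cauchy--Schwarz inequality,
$g(t)=\int\psi(u)e^{-iut}\,du$ with
$$
\|\psi\|_{L^1}\ll\|g\|_{L^2}+\|g'\|_{L^2}\ll Mq^{-\delta/2}\log q .
$$
The function $\psi$ is real, since $g(-t)=\overline{g(t)}$. Putting
$x=e^u$ exhibits $\cR f$ as an element of $\cM$ of norm
$\|\psi\|_{L^1}$.
\end{proof}

\subsection{The functional equation}

\begin{proof}[Proof of Theorem~\ref{thm:prescribed}]
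By Lemmas~\ref{lem:move} and~\ref{lem:R}, once $q$ is large enough we
have $\|\cR1\|\leq1/40$, and $\|\cR e_w\|\leq\|w\|/4$ for all $w\in\cM$.
Fix such a $q$. By Lemma~\ref{lem:N}, the map
$$
w\longmapsto\cR(1+e_w)-N(w)
$$
has Lipschitz constant at most $1/2$ on the ball $\|w\|\leq1/20$, and it
sends $0$ to an element of norm at most $1/40$. It therefore maps the
ball to itself and has a fixed point $w$.

Put $F=HE_w$ and $f=1+e_w$. On the line $\sigma=c$,
\begin{equation}\label{eq:match}
E_w=1+P_w+N(w)=1+e_w+\bigl(w+N(w)\bigr)=f+\cR f .
\end{equation}

For $1-c<\sigma<c$ define
$$
\Phi(s):=\frac1{2\pi i}\int_{(a)}W(z)f(z)K(z,s)\,dz,
\qquad\max(\sigma,1-\sigma,c-\delta)<a<c .
$$
By Cauchy's theorem this does not depend on $a$. Thus $\Phi$ is
holomorphic in the strip, and $\Phi(s)=\Phi(1-s)$. If
$c-\delta<\sigma<c$, we move the line of integration to $(c-\delta)$. The
only pole crossed is $z=s$, and so
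\begin{equation}\label{eq:Phi}
B(s)\Phi(s)=G(s)H(s)f(s)+B(s)\,If(s).
\end{equation}
The right side is continuous up to the line $\sigma=c$. There it equals
$GH(f+\cR f)$, which is $GF$ by \eqref{eq:match}.

The function $GF$ is holomorphic in $\sigma>c$ and continuous in
$\sigma\geq c$. By Morera's theorem,
$$
\Lambda(s):=
\begin{cases}
G(s)F(s),&\sigma\geq c,\\
B(s)\Phi(s),&1-c<\sigma<c,\\
G(1-s)F(1-s),&\sigma\leq1-c
\end{cases}
$$
is entire. It satisfies $\Lambda(s)=\Lambda(1-s)$.

Taking $a=c-\delta/4$ shows that $\Lambda$ is bounded for
$\frac12\leq\sigma\leq c-\delta/2$, and \eqref{eq:Phi} shows that it is
bounded for $c-\delta/2\leq\sigma\leq c$. For $\sigma\geq c$ we have
$F(s)\ll\br t$. Hence $\Lambda$ has finite order, and so has the entire
function $F=\Lambda/G$. Finally, $B\Phi$ vanishes on $\cZ$, and $G$ has
neither zeros nor poles there.
\end{proof}

\section{The distribution modulo one}\label{sect:mod1}

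We apply Theorem~\ref{thm:prescribed} to sets made of finitely many
vertical progressions. For these the statistic $D_h$ is governed by the
periodic function
\begin{equation}\label{eq:Theta}
\Theta_h(z):=\frac1{\pi\alpha}\sum_{n=-\infty}^\infty
k_h\Bigl(z+\frac{in}\alpha\Bigr)
=\sum_{k=-\infty}^\infty\frac{e^{2\pi k\alpha z}}{\cosh2\pi k\alpha h},
\qquad|\Re z|<h .
\end{equation}
The two series agree by \eqref{eq:FT} and Poisson summation. The first
shows that $\Re\Theta_h>0$. The integral of $\Theta_h(z-it)$ against a
symmetric measure is real.

\begin{lem}\label{lem:atoms}
Let $0<h<1/2$. Let $\nu$ be a positive symmetric measure on $C_\alpha$,
with finite support contained in $|\Re z|<h$, such that
$$
\sup_{t\in\R}\int\Theta_h(z-it)\,d\nu(z)<1 .
$$
Then for every large integer $d$ there is an $F\in\cS$ of degree $d$, of
the kind described in Theorem~\ref{thm:prescribed}, such that
$$
\liminf_{T\to\infty}\mu_{F,T}(\{z\})\geq\nu(\{z\})
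\qquad\text{for all }z\in C_\alpha .
$$
\end{lem}

\begin{proof}
Choose $\eta\in(0,1)$ so that the supremum is at most $1-\eta$, and
$b\in(0,h)$ so that $\nu$ is supported in $|\Re z|\leq b$. Let
$d\geq d_0(b,h,\eta)$.

Consider the points $\rho=\beta+i\gamma$ with $\gamma\geq1$ for which
$\rho-\frac12$ lies above an atom $z$ of $\nu$. We put both $\rho$ and
$\bar\rho$ in $\cZ$, with multiplicity
$$
\Bigl\lfloor\nu(\{z\})\,\frac d{2\pi\alpha}\log\gamma\Bigr\rfloor .
$$
Then $\cZ$ has the required symmetries, and $D_h(\cZ;t)$ is even in $t$.

Let $t\geq0$. The points of $\cZ$ in the lower half-plane contribute
$O(1)$ to $D_h(\cZ;t)$. For the others we use
$\log\gamma\leq\log\br t+|\gamma-t|$, together with the positivity and
exponential decay of $\Re k_h$. This gives
$$
D_h(\cZ;t)\leq\frac d2\log\br t\int\Theta_h(z-it)\,d\nu(z)+O(1),
$$
so \eqref{eq:hyp} holds. Let $F$ be given by
Theorem~\ref{thm:prescribed}. The number of points of $\cZ$ above $z$
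with $0<\gamma\leq T$ is asymptotic to
$\nu(\{z\})\frac d{2\pi}T\log T$, and hence to $\nu(\{z\})N(T)$.
\end{proof}

The next result is the converse of Theorem~\ref{thm:necessary}.

\begin{thm}\label{thm:sufficient}
Let $\mu$ be a Landau measure, and let $U$ be a neighbourhood of $\mu$ in
the space of probability measures on $C_\alpha$. Then for every large
integer $d$ there is an $F\in\cS$ of degree $d$ such that
$\mu_{F,T}\in U$ for all large $T$.
\end{thm}

\begin{proof}
We measure the distance between probability measures by testing against
$1$--Lipschitz functions bounded by $1$. This metric gives the weak
topology. Let $\eta>0$ be small. We modify $\mu$ three times, keeping it
symmetric and moving it by less than $\eta$ each time.

First convolve $\mu$ in the imaginary direction with a Fej\'er kernel of
large degree $L$. The result $\mu_1$ is again a Landau measure. In
addition,
\begin{equation}\label{eq:Fejer}
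\int\varphi(\Re z)\,e^{2\pi ik\alpha\Im z}\,d\mu_1(z)=0
\qquad(|k|>L)
\end{equation}
for every continuous $\varphi$.

Next let $\mu_2$ be the image of $\mu_1$ under $x+iy\mapsto rx+iy$, where
$0<r<1$, and let $m_k=\int e^{2\pi k\alpha z}\,d\mu_2$. By
\eqref{eq:Fejer}, $m_k=0$ for $|k|>L$. For $0<|k|\leq L$,
\eqref{eq:Landau} shows that $m_k\to0$ as $r\to1$. We may thus fix $r$,
close to $1$, so that $\sum_{k\neq0}|m_k|\leq\eta/2$. Fix also
$h\in(r/2,1/2)$. By \eqref{eq:Theta},
$$
\int\Theta_h(z-it)\,d\mu_2(z)\leq1+\frac\eta2\qquad(t\in\R).
$$

The function $\Theta_h$ is uniformly continuous on $|\Re z|\leq r/2$. So
we can approximate $\mu_2$ by a symmetric probability measure $\mu_3$,
with finite support in this region, for which the same integrals are at
most $1+\eta$.

Now apply Lemma~\ref{lem:atoms} to $\nu=(1-\eta)\mu_3$. For the resulting
$F$, the measure $\mu_{F,T}-\mu_3$ has total variation at most
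$2\eta+o(1)$. Hence $\mu_{F,T}$ is within $5\eta+o(1)$ of $\mu$, and it
lies in $U$ for all large $T$ if $\eta$ is small enough.
\end{proof}

\section{Application: zeros in progressions and in arcs}\label{sect:AP}

Putnam \cite{Putnam} proved that the positive zeros of
$\zeta(\frac12+it)$ contain no infinite arithmetic progression. Li and
Radziwi{\l}{\l} \cite{LR} showed that $\zeta$ is non-zero at no fewer
than a third of the points of any vertical progression on the critical
line. In $\cS$, by contrast, a progression can carry most of the zeros.

\subsection{The largest proportion in a progression}

The following theorem contains \eqref{eq:sup}.

\begin{thm}\label{thm:AP}
Let $\alpha>0$.
\begin{enumerate}
\item Every $F\in\cS$ satisfies
$$
\limsup_{T\to\infty}\frac1{N(T)}
\#\{0<\gamma\leq T:\ \alpha\gamma\in\Z\}\leq\kappa(\alpha).
$$
\item If $0<\kappa<\kappa(\alpha)$, then for every large integer $d$
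there is an $F\in\cS$ of degree $d$, of the kind described in
Theorem~\ref{thm:prescribed}, with
$$
\liminf_{T\to\infty}\frac1{N(T)}
\#\{0<\gamma\leq T:\ \beta=\tfrac12,\ \alpha\gamma\in\Z\}\geq\kappa .
$$
\end{enumerate}
\end{thm}

\begin{proof}
Note that $\Theta_h(0)\to1/\kappa(\alpha)$ as $h\to1/2$ from either side.

For (1), take $h>1/2$. The second series in \eqref{eq:Theta} converges
uniformly on $C_\alpha$, so Theorem~\ref{thm:necessary} gives
$$
\lim_{T\to\infty}\int\Re\Theta_h\,d\mu_{F,T}=1 .
$$
The integrand is positive. A zero with $\alpha\gamma\in\Z$ corresponds to
a real point $x$ of $C_\alpha$, and there
$$
\Theta_h(x)=\sum_{k=-\infty}^\infty
\frac{\cosh2\pi k\alpha x}{\cosh2\pi k\alpha h}\geq\Theta_h(0).
$$
Hence the upper limit is at most $1/\Theta_h(0)$. Let $h$ decrease to
$1/2$.

For (2), choose $h<1/2$ with $\kappa\,\Theta_h(0)<1$. By
\eqref{eq:Theta} we have $\Theta_h(-it)\leq\Theta_h(0)$ for real $t$. So
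Lemma~\ref{lem:atoms} applies to $\nu=\kappa\,\delta_0$.
\end{proof}

\begin{cor}
For every $\alpha>0$ there is an $F\in\cS$ for which the numbers
$\alpha\gamma$ are not uniformly distributed modulo one.
\end{cor}

\begin{remark}
The failure is not caused by counting zeros with multiplicity. Move each
point of $\cZ$ vertically by at most $e^{-|\gamma|}$, respecting the
symmetries, so that the points become distinct. This changes
$D_h(\cZ;t)$ by $O(1)$, and Theorem~\ref{thm:prescribed} still applies.
We obtain an $F$ with at least $(\kappa+o(1))N(T)$ distinct zeros up to
height $T$ along which $\alpha\gamma$ tends to $0$ modulo one.
\end{remark}

\subsection{A positive proportion in every arc}

A weak form of equidistribution does hold throughout $\cS$, with a
constant which is independent of the degree.

\begin{thm}
Let $\alpha>0$, and let $A\subset\R/\Z$ be a non-empty open arc. There is
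a constant $c(\alpha,A)>0$ such that every $F\in\cS$ satisfies
$$
\liminf_{T\to\infty}\frac1{N(T)}
\#\{0<\gamma\leq T:\ \alpha\gamma\in A\}\geq c(\alpha,A).
$$
\end{thm}

\begin{proof}
Let $V=\{z\in C_\alpha:\alpha\Im z\in A\}$, an open subset of $C_\alpha$.
Suppose that some Landau measure $\mu$ has $\mu(V)=0$. The map
$v=e^{2\pi\alpha z}$ takes $C_\alpha\setminus V$ to a compact set which
omits $0$ and has connected complement. By Runge's theorem there is a
polynomial $R$ with $|vR(v)-1|\leq1/2$ on this set. But
$\int vR(v)\,d\mu=0$ by \eqref{eq:Landau}, which is a contradiction.

The Landau measures form a compact set, on which $\mu\mapsto\mu(V)$ is
positive and lower semicontinuous. Let $c(\alpha,A)$ be its minimum, and
apply Theorem~\ref{thm:necessary}.
\end{proof}

\end{document}
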